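\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\uf}{{\mathfrak u}}
\newcommand{\bs}{\backslash}
\newcommand{\ve}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
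\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Torsion with constant coefficients]
{Torsion in the integral cohomology of arithmetic quotients of
$\SL(n,\R)/\SO(n)$ for $n\ge 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds for the torsion in the cohomology of congruence subgroups
of $\SL(n,\Z)$, $n\ge5$, with no acyclicity assumption on the coefficients. In
particular they hold for constant coefficients. For a suitable fixed $m$, the
torsion in $H^\ast(\Gamma(m)\cap\Gamma_0(N),\Z)$ has order at least $\exp(cN^2)$
if $n=5$ and at least $\exp(cN^3)$ if $n\ge6$. For the principal congruence
subgroups $\Gamma(mN)$ of $\SL(5,\Z)$ and $\SL(6,\Z)$ it has order at least
$\exp(c\vol^{3/4})$. The classes are detected by analytic torsion on a face of
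the Borel--Serre boundary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Analytic torsion is the main tool for proving that the cohomology of an
arithmetic group contains a large amount of torsion. We recall how it is used by
Bergeron and Venkatesh \cite{BV}. Let $Z$ be a closed Riemannian manifold of odd
dimension and let $\cM$ be a local system of free $\Z$-modules of finite rank on
$Z$ whose cohomology is finite. Choose a metric in the flat bundle
$\cM\otimes\R$ and let $\zeta_p(s)$ be the zeta function of the Laplace operator
on $p$-forms. By M\"uller's theorem \cite{Mu} (see also \cite[\S 2]{BV}),
\begin{equation}\label{cm}
\frac12\sum_p(-1)^p\,p\,\zeta_p'(0)=\sum_j(-1)^{j+1}\log|H^j(Z,\cM)|.
\end{equation}
Now let $Z$ run through a tower of compact arithmetic quotients of a symmetric
space, with injectivity radius tending to infinity. Suppose that $\cM$ comes from
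an algebraic representation whose irreducible constituents $\tau$ satisfy
$\tau\not\cong\tau_\theta$, where $\theta$ is the Cartan involution. Such
coefficients are strongly acyclic: the Laplace operators have a uniform spectral
gap. The left hand side of \eqref{cm}, divided by the volume, then converges. The
limit is nonzero exactly when the fundamental rank $\delta$ equals $1$. For
$\SL(n,\R)$ this means $n=3$ or $n=4$.

For noncompact quotients of $\SL(n,\R)/\SO(n)$, Matz and M\"uller \cite{MM1}
defined a regularized analytic torsion, and in \cite{MM2}, \cite{MM3} they
determined its limiting behavior. Consequences for cohomology have been obtained
in $\Q$-rank one, for instance in \cite{Pf}, \cite{MR1}, \cite{MR2} and \cite{Be}.
The limit formulas in all of these papers need $\tau\not\cong\tau_\theta$, and
the removal of this condition is singled out as a problem in \cite{MM1}. It
excludes the case of greatest interest, namely constant coefficients.

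If $\delta\ne1$, the torsion is conjectured to grow subexponentially. For
principal congruence subgroups of $\SL(n,\Z)$ this is proved in \cite{ABFG} in
homological degrees at most $n-2$. The actual order of growth is not understood.
Ash, Gunnells, McConnell and Yasaki \cite{AGMY} studied it numerically for the
groups $\Gamma_0(N)$, together with torsion that appears to come from groups of
lower rank. Following them, Berland \cite[\S 1.1]{Be} records as open the
question whether one should expect polynomial or only subexponential growth.

In this paper we obtain lower bounds for $\SL(n,\Z)$, $n\ge5$, which hold for
constant coefficients. Let $\Gamma(N)\subset\SL(n,\Z)$ be the principal
congruence subgroup of level $N$. Let $\Gamma_1(N)$ be the stabilizer of the
first basis vector modulo $N$, and $\Gamma_0(N)$ the stabilizer of the line that
it spans. By an \emph{algebraic lattice} we mean a representation $L\neq0$ of the
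group scheme $\SL(n)$ over $\Z$ on a free $\Z$-module of finite rank. Every
nonzero rational representation of $\SL(n)$ is spanned by one. Let $L^\ast$ be
the dual lattice. For a torsion free subgroup $\Gamma$ of finite index put
\[
t(\Gamma,L):=\sum_j\log|H^j(\Gamma,L)_{\tors}|.
\]
Our first main result is the following theorem.

\begin{theo}\label{th1}
Let $n\ge5$. Put $\kappa=2$ if $n=5$ and $\kappa=3$ if $n\ge 6$. There is an
integer $m_0\ge3$ with the following property. For every multiple $m$ of $m_0$
there exists $c>0$ such that
\[
t(\Gamma(m)\cap\Gamma_0(N),\Z)\ge cN^{\kappa},\qquad
t(\Gamma(m)\cap\Gamma_1(N),\Z)\ge cN^{\kappa+1}
\]
for all sufficiently large $N$ prime to $m$. The same holds with $\Z$ replaced by
$L\oplus L^\ast$ for an arbitrary algebraic lattice $L$, with $m_0$ and $c$
depending on $L$.
\end{theo}

In particular, the order of the torsion is not bounded by any power of the index,
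even along prime values of $N$. The proof shows that the sum defining $t$ may be
restricted to the degrees $j\ge\binom n2-10$. For principal congruence subgroups
we have the following result.

\begin{theo}\label{th2}
Let $n=5$ or $n=6$. There is an integer $m_0\ge3$ such that for every multiple $m$
of $m_0$ there exists $c>0$ with
\[
t(\Gamma(mN),\Z)\ge c\,\frac{[\SL(n,\Z):\Gamma(N)]}{N^{2n-4}}
\]
for all sufficiently large $N$ prime to $m$.
\end{theo}

The right hand side has order $N^{18}$ for $n=5$ and $N^{27}$ for $n=6$, while the
volume has order $N^{24}$ and $N^{35}$, respectively.

We now describe the method. Let $n=a+2$ with $a\in\{3,4\}$, and let $P$ be the
parabolic subgroup of type $(a,2)$, with unipotent radical $U$. The semisimple
part $\SL(a)\times\SL(2)$ of its Levi subgroup has fundamental rank one. Even for
constant coefficients, the cohomology of $U$ contains a strongly acyclic
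representation of $\SL(a)$, and this happens in one of the two highest degrees.
So there should be much torsion on the face of the Borel--Serre boundary that
belongs to $P$. The use of the boundary to pass from a Levi subgroup to the
ambient group goes back to Harder, and it is applied to torsion classes in
\cite{Sc}. Three points have to be settled in order to obtain a lower bound.

First, we need exponential growth for the Levi factor. This step is auxiliary and
we prove only the version that we use, Proposition \ref{prop-limit}. We twist by
a character of a principal congruence subgroup which is nontrivial on every
unipotent radical, and apply \eqref{cm} to the double of a truncated manifold.
The exhaustion argument is modeled on L\"uck and Schick \cite{LS}. The small
eigenvalues are controlled by homotopy invariance in the sense of Gromov and
Shubin \cite{GS}, using abelian normal subgroups of the parabolic subgroups as in
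\cite{ABFG}.

Second, Kostant's decomposition of the cohomology of $U$ has denominators. They
are bounded, but they could destroy a group of exponential order, and we do not
know that the torsion of the Levi factor involves any other primes. In
Proposition \ref{prop-face} we show that such a loss would force large cohomology
modulo one of these primes, which again gives torsion on the face.

Third, a torsion class on the boundary may be the restriction of a class of
infinite order, in which case it gives no torsion in the cohomology of the group.
Our classes lie above the range of cuspidal cohomology, and the twisting character
does not occur in the residual spectrum. This excludes that possibility. Finally,
the groups with $n\ge7$ are reduced to $n=6$ by means of the Steinberg module.

We add some remarks on what is not proved here. For $n=3$ and $n=4$ one expects
the torsion with constant coefficients to grow exponentially in the volume. We do
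not prove this, and our method gives no bound for constant coefficients in these
two cases. We do not claim that the exponents in Theorems \ref{th1} and \ref{th2}
are optimal, especially for large $n$. We also obtain no information about the
size of the primes that divide the torsion.

The paper is organized as follows. In section \ref{sec-prelim} we introduce the
twisting characters. Sections \ref{sec-trunc}--\ref{sec-tor} deal with $\SL(3)$
and $\SL(4)$. There we construct the truncation, estimate the small eigenvalues
and compute the limit of the analytic torsion. In section \ref{sec-face} we study
the cohomology of the parabolic subgroup. The theorems are proved for $n=5,6$ in
section \ref{sec-56}, and for $n\ge7$ in section \ref{sec-7}.

\section{Preliminaries}\label{sec-prelim}

Put $\Gamma_{\pr}(N)=\Gamma(N)$. For $\ast\in\{0,1,\pr\}$ and coprime $l,N$ let
\[
\Gamma_\ast(l,N):=\Gamma(l)\cap\Gamma_\ast(N).
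\]
We add a superscript to indicate the size of the matrices when necessary. If
$l\ge3$, this group is torsion free. By \cite{BS} it has a finite classifying
space and cohomological dimension $\nu_n=\binom n2$. The dimension of
$\SL(n,\R)/\SO(n)$ is $d_n=\nu_n+n-1$. Note that $\Gamma(l)$ acts trivially on
$L/lL$ for every algebraic lattice $L$.

Parabolic subgroups are proper and defined over $\Q$. Such a group $Q$ is the
stabilizer of a flag of direct summands of $\Z^n$, which can be reduced modulo any
prime. We write $U_Q$ for the unipotent radical, and $\Gamma_Q=\Gamma\cap Q$.

Throughout, $m$ is a fixed multiple of $36$, and $N$ runs through the positive
integers prime to $m$. The letter $q$ denotes one of the primes $2$ and $3$. Put
\[
\cO=\Z[e^{2\pi i/6}],\qquad \cO_q=\cO[1/q].
\]
These rings are principal ideal domains. If $\zeta$ is a root of unity of order
$6$ (resp.\ $q$), then $\zeta-1$ is a unit of $\cO$ (resp.\ $\cO_q$).

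\subsection{Elliptic characters}
For an integral $n\times n$ matrix $\xi$ define
\[
\psi_\xi(\gamma):=\exp\bigl(2\pi i\tr(\xi(\gamma-1))/m\bigr),\qquad
\gamma\in\Gamma(m/6).
\]
Since $m$ divides $(m/6)^2$, this is a character with values in $\cO^\times$. It
is trivial on $\Gamma(m)$, and its restriction to $\Gamma(m/q)$ has order dividing
$q$.

\begin{lem}\label{lem-flag}
The character $\psi_\xi$ is trivial on $\Gamma(mN/q)\cap U_Q$ if and only if $\xi$
preserves the reduction modulo $q$ of the flag of $Q$.
\end{lem}
\begin{proof}
The group consists of the matrices $1+(mN/q)Y$ with $Y$ integral in the Lie
algebra of $U_Q$. On such a matrix the character equals
$\exp(2\pi iN\tr(\xi Y)/q)$. Over $\F_q$, the annihilator of this Lie algebra for
the trace form is the algebra of matrices that preserve the flag.
\end{proof}

We call $\xi$ \emph{elliptic} if its characteristic polynomial is irreducible
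modulo $2$ and modulo $3$. Elliptic companion matrices exist in every size. The
corresponding characters are familiar from Howe's construction of supercuspidal
representations \cite{Ho}.

\subsection{Induced representations}\label{ss-ind}
The following notation is in force until the end of section \ref{sec-tor}. Let
$a\in\{3,4\}$, let $\xi$ be elliptic of size $a$, and let $\psi=\psi_\xi$. Fix
$\ast\in\{0,1,\pr\}$ and $l\in\{m/6,m/3,m/2\}$. Put
\[
\Gamma=\Gamma^a(l),\qquad \Gamma_N=\Gamma^a_\ast(l,N),\qquad
\rho_N=\Ind_{\Gamma_N}^\Gamma\psi=\psi\otimes\C[\Gamma/\Gamma_N].
\]
The representation $\rho_N$ is unitary. By strong approximation its dimension is
\[
v_N:=[\SL(a,\Z):\Gamma^a_\ast(N)].
\]
If $Q$ is a maximal parabolic subgroup, then $A=\Gamma\cap U_Q$ is free abelian.
In a suitable basis of $\Z^a$ it has a basis $z_1,\dots,z_k$ consisting of
elementary matrices $1+le_{ij}$. For a character $\chi$ of $A$ put
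$|\chi|=\max_i|\chi(z_i)-1|$.

\begin{lem}\label{lem-rho}
\textup{(a)} If $\gamma\in\Gamma$, $\gamma\neq1$, then $\tr\rho_N(\gamma)/v_N\to0$
as $N\to\infty$.

\noindent\textup{(b)} There is $C>0$ such that for all $N$ and $0<\ve\le1$, the
number of characters $\chi$ in $\rho_N|_A$ with $|\chi|<\ve$, counted with
multiplicity, is at most $C\ve^{1/2}v_N$.
\end{lem}
\begin{proof}
The set $\Gamma/\Gamma_N$ maps equivariantly onto $\mathbb P^{a-1}(\Z/N\Z)$, with
fibers of equal size. The primitive vectors form a proportion at least
$1/\zeta(3)$ of $(\Z/N\Z)^a$.

(a) If $\gamma$ fixes the line through $w$, then $w\wedge\gamma w\equiv0$ modulo
$N$. As $\gamma$ is not scalar, this is a nontrivial polynomial condition on $w$.
The proportion of its solutions modulo a prime power tends to zero as the prime
power tends to infinity. Hence the same is true modulo $N$.

(b) The subgroup $\Gamma(lN)\cap U_Q$ of $N$-th powers in $A$ acts in $\rho_N$
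through $\psi$, which is nontrivial on it by Lemma \ref{lem-flag}. So every
$\chi$ that occurs is nontrivial and has order dividing $6N$. Thus
$|\chi|\ge1/(2N)$, and we may assume that $\ve\ge1/(2N)$.

Write $z_1=1+le_{ij}$ and choose a third index $h$. If $z_1^s$ fixes the line
through $w$, then $sw_jw_h\equiv0$ modulo $N$. So the cycle of $z_1$ through this
line has length at least $N/(\gcd(w_j,N)\gcd(w_h,N))$. The mean value of
$\gcd(\cdot,N)$ is at most the number of divisors of $N$. It follows that $z_1$
has $O(N^{-1/2}v_N)$ cycles on $\Gamma/\Gamma_N$. A cycle of length $s$ contributes
$s$ equally spaced eigenvalues to $\rho_N(z_1)$, and at most $\ve s+1$ of them lie
within $\ve$ of $1$. The number in question is therefore
$O((\ve+N^{-1/2})v_N)=O(\ve^{1/2}v_N)$.
\end{proof}

\section{Truncation and the double}\label{sec-trunc}

Let $\widetilde X=\SL(a,\R)/\SO(a)$ and $X=\Gamma\bs\widetilde X$. The dimension
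$d=d_a$ is $5$ or $9$.

\subsection{The height function}
We use a smooth version of the instability function of Stuhler and Grayson
\cite{Gr}.

\begin{lem}\label{lem-height}
There is a smooth function $f\colon X\to\R$ with compact sublevel sets and the
following properties. On $\{f\ge6\}$ the norm of $\nabla f$ is bounded away from
zero and $\nabla^kf$ is bounded for every $k\ge1$. Moreover
$\vol\{f\ge R\}=O(e^{-R})$.
\end{lem}
\begin{proof}
Regard $x\in\widetilde X$ as an inner product on $\R^a$ for which $\Z^a$ has
covolume $1$. For a rational subspace $W$ let $\vol_x(W)$ be the covolume of
$W\cap\Z^a$ in $W$, and let $c_W=\dim W\cdot(a-\dim W)$. For $W\ne0,\Q^a$ put
\[
f_W(x)=-c_W^{-1}\log\vol_x(W),\qquad F(x)=\max_Wf_W(x).
\]
On a compact set only finitely many $f_W$ exceed a given bound. The real
stabilizer of $W$ acts transitively on $\widetilde X$ and changes $f_W$ by
constants. So the covariant derivatives of $f_W$ are bounded, uniformly in $W$.

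Suppose that $F(x)\ge0$ and that $W,W'$ are not nested and satisfy
$f_W(x),f_{W'}(x)\ge F(x)-1$. We have
\[
\vol_x(W\cap W')\vol_x(W+W')\le\vol_x(W)\vol_x(W'),\qquad
c_{W\cap W'}+c_{W+W'}\le c_W+c_{W'}-2.
\]
Hence $(c_W+c_{W'})(F(x)-1)\le(c_W+c_{W'}-2)F(x)$, which gives $F(x)\le4$. So if
$F(x)>4$, the subspaces with $f_W(x)\ge F(x)-1$ form a flag.

Choose a smooth function $\phi$ on $\R$ which vanishes on $(-\infty,-1]$, has
$\phi'>0$ elsewhere, and satisfies $\phi(0)=1$. Define $f$ by
\[
\sum_W\phi(f_W(x)-f(x))=1.
\]
Then $f$ is smooth and $\Gamma$-invariant, and $F\le f<F+1$. If $f(x)\ge6$, the
nonzero terms belong to a flag. One of them is at least $1/a$, so
$\sum_W\phi'(f_W-f)$ is bounded away from zero. Implicit differentiation bounds all
derivatives of $f$. It also shows that $\nabla f$ is a convex combination of the
$\nabla f_W$ for $W$ in the flag. Now $\nabla f_W$ is a negative multiple of
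$p_W-\dim W/a$, where $p_W$ is the orthogonal projection onto $W$. For nested
subspaces these endomorphisms have positive inner product. This gives the lower
bound for $|\nabla f|$.

The sublevel sets are compact by Mahler's criterion. If $f(x)\ge R\ge 6$, then by
Minkowski's theorem $\Z^a$ has a nonzero vector of length $O(e^{-R})$. The volume
estimate now follows from Siegel's mean value theorem.
\end{proof}

\subsection{The double}
Let $(\tau,V)$ be an irreducible finite dimensional complex representation of
$\SL(a,\R)$. We equip the flat bundle on $X$ associated to $\tau$ with an
admissible metric $h$, as in \cite{BV}, \cite{MM1}. Put $S=\{f=6\}$. The flow of
$\nabla f/|\nabla f|^2$ identifies $\{f\ge6\}$ with $[6,\infty)\times S$. The
Riemannian metric takes the form $g=|\nabla f|^{-2}ds^2+g_s$. Using parallel
transport along the flow lines, $h$ becomes a family of metrics $h_s$ in a fixed
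flat bundle on $S$. By Lemma \ref{lem-height},
\begin{equation}\label{distort}
g_s\le e^{C|s-s'|}g_{s'},\qquad h_s\le e^{C|s-s'|}h_{s'}.
\end{equation}
Here and in the next two sections $C$ and $c$ denote positive constants which do
not depend on $N$, nor on the parameters $R$ and $\ve$ used below.

For $R\ge20$ let $Y_R=\{f\le R\}$. On $\{R-1\le f\le R\}$ we use a fixed cut-off
function of $s-R$ to interpolate between $(g,h)$ and the product metrics
$(ds^2+g_R,h_R)$. Let $D_R$ be the double of $Y_R$ with the resulting smooth
metrics. It is a closed oriented manifold. Let $\widetilde D_R$ be its
$\Gamma$-covering, induced by the folding map $D_R\to Y_R$. By Lemma
\ref{lem-height}, the flow provides charts of fixed size on $\widetilde X$ in which
$g$ and $h$ are bounded together with their inverses and derivatives. Hence
$\widetilde D_R$ and its bundle have bounded geometry, uniformly in $R$.

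Let $\Delta_p^{R,N}$ be the Laplace operator on $p$-forms on $D_R$ with values in
the flat bundle associated to $\tau\otimes\rho_N$, and let $K_p^{R,N}(t,x,y)$ be its
heat kernel. Let $k_p(t)$ be the pointwise trace of the heat kernel on $V$-valued
$p$-forms on $\widetilde X$. For $\sigma\ge1$ and a function $u(t)$ with an
asymptotic expansion in powers of $t$ at $0$ put
\[
I_\sigma(u):=\frac{d}{ds}\left(\frac1{\Gamma(s)}\int_0^\sigma u(t)t^{s-1}\,dt
\right)\bigg|_{s=0}.
\]

\begin{lem}\label{lem-heat}
For all $p$, all $t>0$ and all $\sigma\ge1$ we have
\begin{align}
\lim_{R\to\infty}\lim_{N\to\infty}v_N^{-1}\Tr e^{-t\Delta_p^{R,N}}
&=2\vol(X)k_p(t),\label{heat1}\\
\lim_{R\to\infty}\lim_{N\to\infty}v_N^{-1}I_\sigma\bigl(\Tr e^{-t\Delta_p^{R,N}}\bigr)
&=2\vol(X)I_\sigma(k_p),\label{heat2}\\
\lim_{N\to\infty}v_N^{-1}\int_{\{f\ge R-2\}}\tr K_p^{R,N}(1,x,x)\,dx
&\le Ce^{-R}.\label{heat3}
\end{align}
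\end{lem}
\begin{proof}
Let $\widetilde K^R$ be the heat kernel on $V$-valued $p$-forms on
$\widetilde D_R$. We use three standard consequences of bounded geometry, which
hold for $t\le\sigma$ uniformly in $R$ (see \cite{CGT} and \cite[\S 2]{LS}). The
kernel satisfies Gaussian upper bounds. Its expansion on the diagonal as $t\to0$
is uniform. If the ball of radius $r\ge1$ around $x$ is isometric, with its bundle,
to a ball in $\widetilde X$, then $\tr\widetilde K^R(t,x,x)=k_p(t)+O(e^{-cr^2/t})$.

The trace of $K_p^{R,N}(t,x,x)$ is a sum over $\gamma\in\Gamma$. The term
$\gamma=1$ equals $v_N\tr\widetilde K^R(t,x,x)$, and the other terms are bounded by
a constant times $|\tr\rho_N(\gamma)|\,|\widetilde K^R(t,x,\gamma x)|$. Fix $R$. By
the Gaussian bound and Lemma \ref{lem-rho}(a), the sum over $\gamma\ne1$ is
$o(v_N)\,t$ as $N\to\infty$, uniformly in $x$ and $t\le\sigma$. So the limits over
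$N$ are obtained by replacing $v_N^{-1}\tr K_p^{R,N}$ by $\tr\widetilde K^R$. In
view of the volume estimate, this proves \eqref{heat3}.

On the part of $D_R$ where $f\le R/2$ we may take $r=cR$ above. The remaining part
has volume $O(e^{-R/2})$. On it $I_\sigma(\tr\widetilde K^R(\cdot,x,x))$ is
uniformly bounded, and so is $\tr\widetilde K^R(t,x,x)$ for fixed $t$. This gives
\eqref{heat1} and \eqref{heat2}.
\end{proof}

\begin{corollary}\label{cor-betti}
For every $\tau$ we have $\dim H^\ast(\Gamma_N,V\otimes\psi)=o(v_N)$.
\end{corollary}
\begin{proof}
Since $Y_R$ is a retract of $D_R$, this dimension is at most
$\sum_p\Tr e^{-t\Delta_p^{R,N}}$. Apply \eqref{heat1} and let $t\to\infty$. We have
$k_p(t)\to0$, because $\SL(a,\R)$ has no discrete series, so that there are no
nonzero square integrable harmonic $V$-valued forms on $\widetilde X$ \cite{Bo}.
\end{proof}

\section{Estimates for small eigenvalues}\label{sec-small}

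\subsection{Auxiliary results}
We consider bounded complexes of Hilbert spaces with closed, densely defined
differentials. All maps and homotopies are bounded and preserve the domains. We
call such a complex $\cC$ \emph{$(K,r)$-contractible} if there is a map $H$ of
degree $-1$ with $\|H\|\le K$ such that $1-dH-Hd$ has rank at most $r$.

\begin{lem}\label{lem-contr}
Let $K\ge1$.

\noindent\textup{(a)} If $\cC$ is $(K,r)$-contractible, then its Laplacian has at
most $r$ eigenvalues less than $(2K)^{-2}$.

\noindent\textup{(b)} Let $u\colon\cC\to\cC'$ and $w\colon\cC'\to\cC$ be chain maps
with $1-wu=dH_0+H_0d$, and let $K_0$ be a bound for the norms of $u$, $w$ and $H_0$.
If $\cC'$ is $(K,r)$-contractible, then $\cC$ is $(K_0+K_0^2K,r)$-contractible.

\noindent\textup{(c)} Let $\cC$ be finite dimensional, and let $d$ be triangular
with respect to an orthogonal decomposition into $s$ graded subspaces. If the $s$
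diagonal complexes are $(K,r)$-contractible, then $\cC$ is
$(K_0K^s,s^2r)$-contractible, where $K_0$ depends only on $s$ and a bound for $\|d\|$.
\end{lem}
\begin{proof}
(a) Suppose that there are more than $r$ eigenvalues which are at most $\lambda$.
The span of the eigenvectors contains some $x\neq0$ with $x=dHx+Hdx$. Then
\[
\|x\|^2=\langle Hx,d^\ast x\rangle+\langle Hdx,x\rangle\le2K\lambda^{1/2}\|x\|^2.
\]

(b) If $H'$ is the given map on $\cC'$, take $H=H_0+wH'u$.

(c) Let $H$ be the direct sum of the given maps. Then $T=1-dH-Hd$ is a triangular
chain map whose diagonal part has rank at most $sr$. The $s$-th power of its
strictly triangular part vanishes, so $T^s$ has rank at most $s^2r$. The map
$H_1=H(1+T+\dots+T^{s-1})$ satisfies $1-dH_1-H_1d=T^s$.
\end{proof}

Fix a triangulation of $S$, and let $\widetilde S$ be the preimage of $S$ in
$\widetilde X$. For a free abelian group $A$ with a given basis, let
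$\mathcal K(A)$ be the Koszul resolution of $\Z$ over $\Z[A]$.

\begin{lem}\label{lem-koszul}
The chain complex $C_\ast(\widetilde S)$ is homotopy equivalent over $\Z[\Gamma]$ to
a finite iterated mapping cone of shifts of complexes
$\Z[\Gamma]\otimes_{\Z[A]}\mathcal K(A)$, where $A=\Gamma\cap U_Q$ and $Q$ is a
maximal parabolic subgroup.
\end{lem}
\begin{proof}
The sets $\{f\ge R\}$ and the collars of the Borel--Serre boundary are two cofinal
systems of neighborhoods of infinity in $X$. Within each system the inclusions
are homotopy equivalences. So $S$ is homotopy equivalent to the Borel--Serre
boundary, compatibly with the $\Gamma$-coverings. By \cite[\S 8]{BS},
$C_\ast(\widetilde S)$ is therefore quasi-isomorphic over $\Z[\Gamma]$ to the chain
complex of the Tits building. The terms of the latter are finite sums of modules
$\Z[\Gamma/\Gamma_{Q'}]$ with $Q'$ parabolic.

Choose a maximal $Q\supset Q'$. Then $A=\Gamma\cap U_Q$ is normal in $\Gamma_{Q'}$.
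The quotient is a torsion free arithmetic group, so it has a finite classifying
space. Hence $\Z[\Gamma/\Gamma_{Q'}]$ has a finite resolution by finite sums of
copies of $\Z[\Gamma/A]$, and this module is resolved by
$\Z[\Gamma]\otimes_{\Z[A]}\mathcal K(A)$. It remains to note that bounded complexes
of free modules which are quasi-isomorphic are homotopy equivalent.
\end{proof}

\begin{corollary}\label{cor-S}
For all $N$ and $0<\ve\le1$, the cochain complex $C^\ast(S,V\otimes\rho_N)$ is
$(C\ve^{-C},C\ve^{1/2}v_N)$-contractible.
\end{corollary}
\begin{proof}
A fixed matrix over $\Z[\Gamma]$ acts on $V\otimes\rho_N$ with norm bounded
independently of $N$. By Lemma \ref{lem-koszul} and Lemma \ref{lem-contr}(b),(c),
it suffices to treat the Koszul complex of $A$ with coefficients in
$V\otimes\rho_N$. Decompose it according to the characters $\chi$ in $\rho_N|_A$. If
$|\chi|\ge\ve$, choose $i$ with $|\chi(z_i)-1|\ge\ve$. Since $\tau(z_i)$ is
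unipotent, $z_i-1$ has an inverse on $V\otimes\chi$ of norm $O(\ve^{-\dim V})$.
Composing it with the standard null homotopy of $z_i-1$ gives a contraction. If
$|\chi|<\ve$, take the zero map. The rank is estimated by Lemma \ref{lem-rho}(b).
\end{proof}

\subsection{The counting function}
From now on assume that $\tau$ is not self-dual, which for $\SL(a,\R)$ is the
condition $\tau\not\cong\tau_\theta$. Let $\Omega$ be the Casimir element. By the
proof of \cite[Lemma 4.1]{BV}, there is $\eta>0$ such that
$\tau(\Omega)-\pi(\Omega)\ge\eta$ for every irreducible unitary representation
$\pi$ of $\SL(a,\R)$ which contains a $K$-type occurring in the $V$-valued forms. By
Kuga's lemma and direct integral decomposition, the Laplace operator of the
complete manifold $X$ with coefficients in $V\otimes\rho_N$ satisfies
\begin{equation}\label{gap}
\Delta_X\ge\eta\quad\text{for all }N.
\end{equation}
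Let $n_{R,N}(\lambda)$ be the number of eigenvalues of $\bigoplus_p\Delta_p^{R,N}$
in $[0,\lambda]$.

\begin{prop}\label{prop-small}
There are $\lambda_0,\alpha,C>0$ such that for all $R\ge20$ the following holds.

\noindent\textup{(a)} $n_{R,N}(\lambda)\le C(e^{CR}\lambda)^\alpha v_N$ for all $N$
and $0<\lambda\le e^{-CR}$.

\noindent\textup{(b)} $\limsup_{N\to\infty}n_{R,N}(\lambda_0)/v_N\le Ce^{-R}$.

\noindent In particular $H^\ast(D_R,V\otimes\rho_N)=0$ and
$H^\ast(\Gamma_N,V\otimes\psi)=0$ for all $N$.
\end{prop}
\begin{proof}
(a) Split the forms on $D_R$ into even and odd ones under the reflection. The Hodge
star operator identifies the odd eigenforms with the even eigenforms for the dual
bundle, which is of the same kind with $\tau^\ast$ and $-\xi$ in place of $\tau$
and $\xi$. The even eigenforms are those of the $L^2$ de Rham complex $\cC(Y_R)$
with maximal domain. By Lemma \ref{lem-contr}(a) it suffices to show that
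\begin{equation}\label{claim}
\cC(Y_R)\text{ is }(e^{CR}\ve^{-C},C\ve^{1/2}v_N)\text{-contractible for }0<\ve\le1.
\end{equation}

We first prove this for the collar $B=\{R-2\le f\le R\}$ in place of $Y_R$. By
\eqref{distort}, the norms on $\cC(B)$ differ by a factor at most $e^{CR}$ from those
given by fixed metrics on $[0,2]\times S$. For fixed metrics, $\cC([0,2]\times S)$
is homotopy equivalent to $C^\ast(S,V\otimes\rho_N)$ with bounds independent of $N$
(compare \cite{GS}). Indeed, one applies the \v Cech--de Rham argument to a fixed
finite cover whose intersections are bi-Lipschitz to convex sets. It uses only a
partition of unity and the $L^2$-bounded Poincar\'e homotopies of \cite{IL}, and on
each of these sets the bundle of $\rho_N$ is isometrically trivial. So the assertion
for $B$ follows from Corollary \ref{cor-S}.

By \eqref{gap}, the operator $G=d^\ast\Delta_X^{-1}$ is a contraction of $\cC(X)$ of
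norm at most $\eta^{-1/2}$. Let $\varphi$ be a fixed smooth function of $f-R$ which
equals $1$ for $f\le R-5/3$ and $0$ for $f\ge R-4/3$. Let $u\colon\cC(Y_R)\to\cC(B)$
be the restriction. Define $H_0$ on $\cC(Y_R)$ and $w\colon\cC(B)\to\cC(Y_R)$ by
\[
H_0\omega=G(\varphi\omega)|_{Y_R},\qquad
w\omega=(1-\varphi)\omega+G(d\varphi\wedge\omega)|_{Y_R},
\]
where forms are extended by zero. From $dG+Gd=1$ one gets $dw=wd$ and
$1-wu=dH_0+H_0d$. The norms of these maps are bounded independently of $R$ and $N$.
Now \eqref{claim} follows from Lemma \ref{lem-contr}(b).

(b) Let $\lambda_0=\eta/4$ and let $\omega$ be an eigenform on $D_R$ of norm $1$ with
eigenvalue at most $\lambda_0$. Let $b$ be the integral of $|\omega|^2$ over
$\{f\ge R-2\}$. We apply \eqref{gap} to $\varphi\omega$ on the two halves of $D_R$
and obtain
\[
\eta(1-b)\le\|(d+d^\ast)(\varphi\omega)\|^2\le2\lambda_0+Cb.
\]
Hence $b\ge c$. Summing over an orthonormal system of such eigenforms gives
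\[
n_{R,N}(\lambda_0)\le C\sum_p\int_{\{f\ge R-2\}}\tr K_p^{R,N}(1,x,x)\,dx,
\]
and (b) follows from \eqref{heat3}. The last statement follows from (a) by letting
$\lambda\to0$.
\end{proof}

\section{The analytic torsion}\label{sec-tor}

We keep the assumption that $\tau$ is irreducible and not self-dual. Let $E$ be an
algebraic lattice for $\SL(a)$ with $E\otimes\C=V$. The $L^2$-torsion per unit
volume is
\[
t^{(2)}(\tau)=\frac12\sum_p(-1)^p\,p\lim_{\sigma\to\infty}I_\sigma(k_p).
\]
By \cite[Proposition 5.2]{BV}, in fundamental rank one this number is nonzero and
has the sign $(-1)^{(d-1)/2}$. As $d=5$ or $9$, we have $t^{(2)}(\tau)>0$.

\begin{prop}\label{prop-limit}
Let $l=m/6$. Then
\[
\lim_{N\to\infty}\frac1{v_N}\sum_j(-1)^{j+1}\log|H^j(\Gamma_N,E\otimes\cO(\psi))|
=2\vol(X)\,t^{(2)}(\tau).
\]
The only odd degree in which the cohomology can be nonzero is $j=(d+1)/2$.
\end{prop}
\begin{proof}
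Let $\cM=\Ind_{\Gamma_N}^\Gamma(E\otimes\cO(\psi))$. This is a lattice in the real
vector space underlying $V\otimes\rho_N$. Let $A=\Gamma\cap U_Q$ with $Q$ maximal.
By Lemma \ref{lem-flag} for $q=2$ and $q=3$, there is $z\in A\cap\Gamma(N)$ such
that $\psi(z)$ has order $6$. It acts on $\cM$ as $\psi(z)$ times a unipotent
operator. So $z-1$ is invertible on $\cM$, and $H^\ast(A,\cM)=0$. By Lemma
\ref{lem-koszul} we get $H^\ast(S,\cM)=0$. Therefore
\[
H^j(D_R,\cM)\cong H^j(\Gamma,\cM)^2,\qquad
H^j(\Gamma,\cM)\cong H^j(Y_R,\partial Y_R;\cM)\cong H_{d-j}(\Gamma,\cM).
\]
These groups are finite by Proposition \ref{prop-small}. Since $H_i(\Gamma,\cM)$ is
torsion free for $i\ge\nu_a$, they vanish unless $d-\nu_a<j\le\nu_a$. This means
$j=3$ if $a=3$ and $4\le j\le6$ if $a=4$, which proves the second statement.

We apply \eqref{cm} to $D_R$ and $\cM$. Real multiplicities of eigenvalues are
twice the complex ones. So for all $R$ and $\sigma$,
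\begin{equation}\label{split}
\sum_j(-1)^{j+1}\log|H^j(\Gamma,\cM)|=\frac12\sum_p(-1)^pp\left(
I_\sigma\bigl(\Tr e^{-t\Delta_p^{R,N}}\bigr)
+\int_\sigma^\infty\Tr e^{-t\Delta_p^{R,N}}\,\frac{dt}t\right).
\end{equation}
Consider the last integral. The eigenvalues greater than $\lambda_0$ contribute at
most $Ce^{-\lambda_0\sigma}\Tr e^{-\Delta_p^{R,N}}$. An eigenvalue
$\lambda\le\lambda_0$ contributes at most $1+\max(0,-\log\lambda)$. For any $C'>0$
the total contribution of these eigenvalues is therefore at most
\[
(1+C'R)\,n_{R,N}(\lambda_0)+\int_0^{e^{-C'R}}n_{R,N}(\lambda)\,\frac{d\lambda}\lambda.
\]
Take $C'=C+1/\alpha$, with $C$ and $\alpha$ as in Proposition \ref{prop-small}. We
obtain
\[
\limsup_{N\to\infty}\frac1{v_N}\int_\sigma^\infty\Tr e^{-t\Delta_p^{R,N}}\,\frac{dt}t
=O\bigl(e^{-\lambda_0\sigma}+Re^{-R}\bigr).
\]
The left hand side of \eqref{split} does not depend on $R$ or $\sigma$. Divide by
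$v_N$ and let $N$, $R$ and $\sigma$ tend to infinity in this order. The proposition
follows from \eqref{heat2}.
\end{proof}

In the next sections the order of the character has to be invertible in the
coefficient ring. This is the reason for working with two primes.

\begin{corollary}\label{cor-levi}
The groups $H^i(\Gamma^a_\ast(m/q,N),E\otimes\cO_q(\psi))$ are finite. There is
$c>0$ such that for every sufficiently large $N$ there exist $q\in\{2,3\}$ and
$i\ge(d+1)/2$ with
\[
\log|H^i(\Gamma^a_\ast(m/q,N),E\otimes\cO_q(\psi))|\ge cv_N.
\]
\end{corollary}
\begin{proof}
Finiteness follows from Proposition \ref{prop-small} with $l=m/q$. Let
$\Gamma_N=\Gamma_\ast^a(m/6,N)$, $j=(d+1)/2$ and $\mathcal E_q=E\otimes\cO_q(\psi)$.
By Proposition \ref{prop-limit}, $\log|H^j(\Gamma_N,E\otimes\cO(\psi))|\ge2cv_N$ for
some $c>0$ and all large $N$. So $\log|H^j(\Gamma_N,\mathcal E_q)|\ge cv_N$ for at
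least one $q$.

The finite group $\Phi=\Gamma_N/\Gamma^a_\ast(m/q,N)$ does not depend on $N$. Choose
a resolution of $\Z$ by free $\Z[\Phi]$-modules of finite ranks $r_k$ and tensor it
with $\mathcal E_q$. Dimension shifting, which terminates because $\Gamma_N$ has
cohomological dimension $\nu_a$, and Shapiro's lemma give
\[
\log|H^j(\Gamma_N,\mathcal E_q)|\le\sum_{k=0}^{\nu_a-j}r_k
\log|H^{j+k}(\Gamma^a_\ast(m/q,N),\mathcal E_q)|.\qedhere
\]
\end{proof}

\section{The cohomology of a parabolic subgroup}\label{sec-face}

In this section and the next, $n=a+2$ is $5$ or $6$. Let $P\subset\SL(n)$ be the
block upper triangular subgroup of type $(a,2)$, let $U$ be its unipotent radical,
and put $M=\SL(a)\times\SL(2)$. The group $U(l)=U\cap\Gamma(l)$ is free abelian of
rank $2a$. Let $L$ be an algebraic lattice for $\SL(n)$. We regard
$R\Gamma(U(l),L)$ as an object of the derived category of $M(\Z)$-modules.

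\begin{lem}\label{lem-kostant}
There exist algebraic lattices $E'$ for $\SL(a)$ and $E''$ for $\SL(2)$, a degree
$k\in\{2a-1,2a\}$ and an integer $e_1\ge1$ with the following properties. The
representation $E'\otimes\C$ is irreducible and not self-dual. For
$E=E'\otimes E''$ and every $l\ge1$ there are morphisms
\[
E[-k]\longrightarrow R\Gamma(U(l),L)\longrightarrow E[-k]
\]
whose composition is multiplication by $e_1l^{2a}$. If $L=\Z$, they can be chosen so
that the composition is multiplication by $e_1$.
\end{lem}
\begin{proof}
Let $L_\Q=L\otimes\Q$ and let $\uf$ be the Lie algebra of $U$. The complex
$R\Gamma(U(1),L_\Q)$ is computed by the polynomial cochains on $U$, and its
cohomology is $H^\ast(\uf,L_\Q)$. The polynomial cochains form a complex of
algebraic representations of $M$, which are semisimple. Hence
\begin{equation}\label{formal}
R\Gamma(U(1),L)\otimes\Q\cong\bigoplus_kH^k(\uf,L_\Q)[-k].
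\end{equation}
As a representation of $M$, $H^{2a-i}(\uf,L_\Q)$ is dual to $H^i(\uf,L_\Q^\ast)$. Let
$\mu_1\ge\dots\ge\mu_n$ be the highest weight of a constituent of $L_\Q^\ast$. By
Kostant's theorem \cite{Ko}, $H^0(\uf,L_\Q^\ast)$ and $H^1(\uf,L_\Q^\ast)$ contain
irreducible representations of $M$ whose $\SL(a)$-factors have the highest weights
\[
(\mu_1,\dots,\mu_{a-1},\mu_a)\qquad\text{and}\qquad
(\mu_1,\dots,\mu_{a-1},\mu_{a+1}-1).
\]
In a self-dual weight the first and the last difference of consecutive entries are
equal. Since $a\ge3$, the two weights have the same first difference, and they have
different last differences. So one of them is not self-dual. This determines $k$
and a summand $E\otimes\Q$ of $H^k(\uf,L_\Q)$.

The group $M(\Z)$ is of type $\mathrm{FP}_\infty$. So for bounded complexes whose
cohomology is finitely generated over $\Z$, the groups of morphisms in the derived
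category commute with tensoring by $\Q$. Clearing denominators in \eqref{formal}
gives the required morphisms for $l=1$. For general $l$ we compose with restriction
and corestriction between $U(1)$ and $U(l)$. If $L=\Z$, we use instead the
$M(\Z)$-equivariant isomorphism $U(l)\cong U(1)$.
\end{proof}

Put $m_0=36e_1$ and let $m$ be a multiple of $m_0$. If $\ast=\pr$, assume that $L=\Z$.
Let $\xi'$ and $\xi''$ be elliptic of sizes $a$ and $2$, and put
\[
\xi=\diag(\xi',\xi''),\qquad\psi=\psi_\xi,\qquad
\Gamma=\Gamma^n_\ast(m/q,N),\qquad\cL=L\otimes\cO_q(\psi).
\]
Let $l=m/q$ if $\ast\in\{0,1\}$, and $l=mN/q$ if $\ast=\pr$. Then
\[
\Gamma_P=\Gamma_M\ltimes U(l),\qquad\Gamma_M=\Gamma^a_\ast(m/q,N)\times\Gamma^2(l).
\]
The character $\psi$ is trivial on $U(l)$ and equals $\psi_{\xi'}\otimes\psi_{\xi''}$
on $\Gamma_M$. Put $w_N=v_N$ if $\ast\in\{0,1\}$, and $w_N=v_N|\SL(2,\Z/N\Z)|$ if
$\ast=\pr$. Finally let
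\[
i_0=\frac{d_a+3}2,\qquad j_0=i_0+2a-1.
\]
Thus $j_0=9$ if $n=5$, and $j_0=13$ if $n=6$.

\begin{prop}\label{prop-face}
There is $c>0$ such that for every sufficiently large $N$ there exists
$q\in\{2,3\}$ with
\[
\sum_{j\ge j_0}\log|H^j(\Gamma_P,\cL)_{\tors}|\ge cw_N.
\]
\end{prop}
\begin{proof}
Suppose not. Then there is a sequence $N\to\infty$ along which, for both $q$,
\begin{equation}\label{assume}
\log|H^j(\Gamma_P,\cL)_{\tors}|=o(w_N),\qquad j\ge j_0.
\end{equation}
We apply Corollary \ref{cor-levi} to $E'$ and pass to a subsequence on which the
prime $q$ and the degree are constant.

The free group $\Gamma^2(l)$ contains a unipotent element on which $\psi_{\xi''}$ is
nontrivial. So it has no invariants in $E''\otimes\cO_q(\psi_{\xi''})$ modulo any
maximal ideal. Its cohomology with these coefficients is therefore a free
$\cO_q$-module concentrated in degree $1$. The rank is $\rk E''$ times the absolute
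value of the Euler characteristic, which is a fixed positive multiple of $w_N/v_N$.
By the K\"unneth formula there is a fixed $i_1\ge i_0$ such that
\begin{equation}\label{big}
\mathcal H:=H^{i_1}(\Gamma_M,E\otimes\cO_q(\psi))\ \text{ is finite, and }\
\log|\mathcal H|\ge cw_N.
\end{equation}

Let $e=e_1l^{2a}$ if $\ast\in\{0,1\}$, and $e=e_1$ if $\ast=\pr$. This integer does
not depend on $N$, and its prime factors divide $m/q$. By Lemma \ref{lem-kostant},
multiplication by $e$ on $\mathcal H$ factors through $H^{i_1+k}(\Gamma_P,\cL)$. As
$\mathcal H$ is finite, it factors through the torsion subgroup. Since
$i_1+k\ge j_0$, we get from \eqref{assume}
\begin{equation}\label{eH}
\log|e\mathcal H|=o(w_N).
\end{equation}

It remains to estimate $\mathcal H/e\mathcal H$. Let $\mathfrak p$ be a maximal ideal
of $\cO_q$ containing $e$, with residue field $\F$. The Hochschild--Serre spectral
sequence, the K\"unneth formula and Corollary \ref{cor-betti} show that
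$H^\ast(\Gamma_P,\cL)$ has rank $o(w_N)$. Together with \eqref{assume} and the
universal coefficient theorem this gives
\begin{equation}\label{modp}
\dim_\F H^j(\Gamma_P,\cL/\mathfrak p\cL)=o(w_N),\qquad j\ge j_0.
\end{equation}
Put $\beta_i=\dim_\F H^i(\Gamma_M,\F(\psi))$. The characteristic of $\F$ divides
$m/q$. So $\Gamma_P$ acts trivially on $L\otimes\F$, and $\Gamma_M$ acts trivially on
$H^s(U(l),\F)=\Lambda^s\Hom(U(l),\F)$. In the Hochschild--Serre spectral sequence
for $\cL/\mathfrak p\cL$, the term $E_2^{i,s}$ therefore has dimension
$\binom{2a}s\beta_i\rk L$. No differential ends in the top row $s=2a$, and those
which start at the position $(i,2a)$ end in columns of index at least $i+2$. Hence
\[
\beta_i\le\dim_\F H^{i+2a}(\Gamma_P,\cL/\mathfrak p\cL)+C\sum_{i'\ge i+2}\beta_{i'}.
\]
We have $\beta_i=0$ for $i>\nu_a+1$. By \eqref{modp} and descending induction,
$\beta_i=o(w_N)$ for all $i\ge i_0$.

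The group $\Gamma_M$ also acts trivially on $E\otimes\F$. Since
$\mathcal H/\mathfrak p\mathcal H$ embeds in $H^{i_1}(\Gamma_M,E\otimes\F(\psi))$, its
dimension is at most $\beta_{i_1}\rk E=o(w_N)$. This holds for each of the finitely
many $\mathfrak p$ containing $e$. Thus $\log|\mathcal H/e\mathcal H|=o(w_N)$. Together
with \eqref{eH} this contradicts \eqref{big}.
\end{proof}

\section{The cases $n=5$ and $n=6$}\label{sec-56}

We keep the notation of section \ref{sec-face}. Let
$X=\Gamma\bs\SL(n,\R)/\SO(n)$ and let $\partial\overline X$ be the boundary of its
Borel--Serre compactification. The two blocks of $\xi$ are irreducible modulo $q$
and have different sizes. Hence
\begin{equation}\label{inv}
\begin{gathered}
\text{$\xi$ has exactly two nonzero proper invariant subspaces in $\F_q^n$;}\\
\text{they are complementary, of dimensions $a$ and $2$.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem-bdry}
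We have $H^\ast(\partial\overline X,\cL)\cong\bigoplus_QH^\ast(\Gamma_Q,\cL)$, where
$Q$ runs over the $\Gamma$-conjugacy classes of maximal parabolic subgroups.
\end{lem}
\begin{proof}
By \cite{BS}, the boundary is the disjoint union of faces $\Gamma_Q\bs e(Q)$, one for
each conjugacy class of parabolic subgroups. The open faces are those with $Q$
maximal. Each face is a classifying space for $\Gamma_Q$, and it is a bundle of
compact nilmanifolds with fundamental group $\Lambda=\Gamma\cap U_Q$.

Let $Q$ be not maximal. By \eqref{inv} and Lemma \ref{lem-flag}, $\psi$ has order $q$
on $\Lambda$. Let $\Lambda'$ be its kernel. Then $H^\ast(\Lambda,\cO_q(\psi))$ is the
$\psi^{-1}$-eigenspace in $H^\ast(\Lambda',\cO_q)$. It vanishes, because a nilpotent
group acts unipotently on the cohomology of a normal subgroup. Since $L$ has a
filtration whose quotients are trivial $\Lambda$-modules, we get
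$H^\ast(\Lambda,\cL)=0$. So the face of $Q$ has no cohomology with compact supports.

It follows that $H^\ast(\partial\overline X,\cL)$ is the sum of the compactly supported
cohomology groups of the open faces. The boundary of an open face consists of faces
of the kind just treated. So its compactly supported cohomology equals its ordinary
cohomology.
\end{proof}

\begin{lem}\label{lem-interior}
For $j\ge j_0$ the restriction map $H^j(X,\cL)\to H^j(\partial\overline X,\cL)$ has
finite kernel.
\end{lem}
\begin{proof}
Otherwise some nonzero class in $H^j(X,\cL\otimes_{\cO_q}\C)$ is represented by a
compactly supported form, and hence by a nonzero square integrable harmonic form.
By \cite{BG} such forms come from the discrete spectrum. We embed
$L^2(\Gamma(mN)\bs\SL(n,\R))$ in $L^2(\R_{>0}\GL(n,\Q)\bs\GL(n,\A))$, as in
\cite[\S 3]{MM1}. This gives a discrete automorphic representation $\Pi$ of
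$\GL(n,\A)$ with two properties. First,
$H^j(\mathfrak{sl}_n,\SO(n);\Pi_\infty\otimes L)\ne0$. Second, $\Pi_q$ contains the
character $\psi$ or $\psi^{-1}$ of
\[
K=\{k\in\SL(n,\Z_q):k\equiv1\bmod m/q\},
\]
defined by the same formula as before.

The archimedean component of a cuspidal representation has cohomology only in the
degrees from $\lfloor n^2/4\rfloor$ to $\lfloor n^2/4\rfloor+\lfloor(n-1)/2\rfloor$
\cite[Lemme 3.14]{Cl}. The upper end is $8$ for $n=5$ and $11$ for $n=6$. As
$j\ge j_0$, the representation $\Pi$ is not cuspidal.

By M\oe glin and Waldspurger \cite{MW}, $\Pi_q$ is then a subquotient of a
representation induced from a parabolic subgroup $Q$ of $\GL(n)$ with at least two
blocks, all of the same size. As $K$ is compact, the induced representation contains
a function $\Phi\neq0$ which transforms under $K$ by $\psi^{\pm1}$. Choose
$g\in\GL(n,\Z_q)$ with $\Phi(g)\ne0$. Since $\Phi$ is left invariant under $U_Q(\Q_q)$,
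the character $\psi$ is trivial on $K\cap g^{-1}U_Qg$. As in Lemma \ref{lem-flag}, it
follows that $\xi$ preserves a flag in $\F_q^n$ with at least two steps, all of the
same dimension. This contradicts \eqref{inv}, because $a\neq2$.
\end{proof}

\begin{prop}\label{prop-transfer}
For each $q$ and $N$ we have
\[
\sum_{Q}\sum_{j\ge j_0}\log|H^j(\Gamma_Q,\cL)_{\tors}|\le
2\,t(\Gamma_\ast(m,N),L\oplus L^\ast),
\]
where $Q$ runs over the $\Gamma$-conjugacy classes of maximal parabolic subgroups.
\end{prop}
\begin{proof}
Let $j_0\le j\le\nu_n$ and consider the exact sequence
\[
H^j(X,\cL)\longrightarrow H^j(\partial\overline X,\cL)\longrightarrow H^{j+1}_c(X,\cL).
\]
By Lemma \ref{lem-interior}, a class on $X$ whose restriction has finite order has
finite order itself. Therefore
\[
|H^j(\partial\overline X,\cL)_{\tors}|\le|H^j(X,\cL)_{\tors}|\cdot
|H_c^{j+1}(X,\cL)_{\tors}|.
\]
By Poincar\'e duality and the universal coefficient theorem, the last factor is the
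order of $H^{d_n-j}(\Gamma,L^\ast\otimes\cO_q(\psi^{-1}))_{\tors}$.

The quotient $\Gamma/\Gamma_\ast(m,N)$ is a $q$-group through which $\psi$ factors. So
$H^j(\Gamma,\cL)$ is a direct summand of $H^j(\Gamma_\ast(m,N),L)\otimes\cO_q$, and
similarly for $L^\ast$. Tensoring a finite group with $\cO_q$ at most squares its
order. Now sum over $j$ and use Lemma \ref{lem-bdry}.
\end{proof}

The degrees $j$ and $d_n-j$ used in this proof are at least $n-1\ge\nu_n-10$.

\begin{proof}[Proof of Theorem \ref{th1} for $n=5,6$]
Let $\ast\in\{0,1\}$ and keep only the term $Q=P$ in Proposition \ref{prop-transfer}.
By Proposition \ref{prop-face} we get $t(\Gamma_\ast(m,N),L\oplus L^\ast)\ge cv_N$ for
all large $N$. We have $v_N\ge N^{a-1}$ if $\ast=0$ and $v_N\ge N^a/\zeta(3)$ if
$\ast=1$, and $a-1=\kappa$. For constant coefficients take $L=\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\ast=\pr$ and $L=\Z$. The group $\Gamma(m/q)$ normalizes $\Gamma=\Gamma(mN/q)$
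and preserves $\psi$. So all its conjugates of $P$ give the same contribution to the
left hand side in Proposition \ref{prop-transfer}. The image of $\Gamma(m/q)\cap P$ in
$\Gamma(m/q)/\Gamma=\SL(n,\Z/N\Z)$ has order $w_NN^{2a}$. Hence these conjugates fall
into $|\SL(n,\Z/N\Z)|/(w_NN^{2a})$ classes under $\Gamma$. For suitable $q$ each class
contributes at least $cw_N$ by Proposition \ref{prop-face}, and $2a=2n-4$.
\end{proof}

\section{The case $n\ge7$}\label{sec-7}

Let $\ast\in\{0,1\}$ and $m\ge3$. Put $\Gamma=\Gamma^n_\ast(m,N)$ and
$\Gamma'=\Gamma_\ast^{n-1}(m,N)$. We embed $\Gamma'$ in $\Gamma$ as the upper left
block. An algebraic lattice $L$ for $\SL(n)$ is the direct sum of its weight spaces for
the cocharacter $\diag(s,\dots,s,s^{1-n})$. Let $L_-$ and $L_+$ be the spaces of lowest
and highest weight. They are algebraic lattices for $\SL(n-1)$, and
$(L^\ast)_+=(L_-)^\ast$. The following lemma uses the product and the parabolic
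restriction maps of Steinberg modules, for which see \cite{Re} and \cite{AMP}.

\begin{lem}\label{lem-steinberg}
For every $k$, each of the groups $H^{\nu_{n-1}-k}(\Gamma',L_\pm)$ is isomorphic to a
direct summand of $H^{\nu_n-k}(\Gamma,L)$.
\end{lem}
\begin{proof}
For a $\Q$-vector space $W$, the Steinberg module $\St(W)$ is the group of cycles in
the free abelian group on the complete flags of $W$. It is generated by the apartment
classes $[w_1,\dots,w_r]$ of the bases of $W$. By Borel--Serre duality
\cite[\S 11]{BS},
\[
H^{\nu_n-k}(\Gamma,L)\cong H_k(\Gamma,\St(\Q^n)\otimes L),
\]
and similarly for $\Gamma'$. Write $\Q^n=W\oplus\Q e_n$ with $W=\Q^{n-1}$. The product map
\[
\St(W)\to\St(\Q^n),\qquad[w_1,\dots,w_{n-1}]\mapsto[w_1,\dots,w_{n-1},e_n],
\]
and the inclusion $L_\pm\subset L$ induce a homomorphism
\[
\iota\colon H_k(\Gamma',\St(W)\otimes L_\pm)\to H_k(\Gamma,\St(\Q^n)\otimes L).
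\]
We construct a left inverse.

In the case of $L_-$ let $Z_0=W$, and in the case of $L_+$ let $Z_0=\Q e_n$. Let $Q$ be
the stabilizer of $Z_0$. Keeping only the flags that contain $Z_0$ defines a
$\Gamma_Q$-map from $\St(\Q^n)$ to $\St(W)$, respectively to
$\St(\Q^n/\Q e_n)\cong\St(W)$. A cycle involves only finitely many flags. So summing
over the orbit $\Gamma Z_0$ gives a $\Gamma$-map
$\St(\Q^n)\to\Z[\Gamma]\otimes_{\Z[\Gamma_Q]}\St(W)$. Taking the upper left block is a
retraction $\Gamma_Q\to\Gamma'$, and the projection $L\to L_\pm$ is compatible with it.
Using Shapiro's lemma we obtain
\[
H_k(\Gamma,\St(\Q^n)\otimes L)\longrightarrow H_k(\Gamma_Q,\St(W)\otimes L)
\longrightarrow H_k(\Gamma',\St(W)\otimes L_\pm).
\]

In the apartment of $w_1,\dots,w_{n-1},e_n$, every hyperplane other than $W$ contains
$e_n$, and every line other than $\Q e_n$ lies in $W$. All subspaces in $\Gamma Z_0$
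have the same reduction modulo $m$. So $Z_0$ is the only member of its orbit that occurs
in this apartment. Hence the composition of the map above with $\iota$ is the identity
up to sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1} for $n\ge7$]
We apply Lemma \ref{lem-steinberg} to $L_-\subset L$ and to $(L^\ast)_+\subset L^\ast$.
This gives
\[
t(\Gamma^n_\ast(m,N),L\oplus L^\ast)\ge
t(\Gamma^{n-1}_\ast(m,N),L_-\oplus(L_-)^\ast).
\]
The theorem follows from the case $n=6$ by induction. The distance of the degree from
the cohomological dimension is preserved at each step, which proves the remark after
Theorem \ref{th1}.
\end{proof}

\end{document}
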